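\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\power}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cat}{{}^\frown}
\newcommand{\tup}[1]{\langle#1\rangle}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cl}{cl}
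\DeclareMathOperator{\val}{val}

\title{Small strong partition cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03E25; Secondary 03E02, 03E55, 03E35}
\keywords{Strong partition property, measurable cardinals, symmetric extensions, Radin forcing}

\begin{document}
\begin{abstract}
We show that the strong partition property can be forced. Over a model of $\ZFC$ with a $(\kappa+2)$-strong cardinal $\kappa$, we construct a symmetric extension in which countable choice holds and $\omega_1\to(\omega_1)^{\omega_1}_2$. Over $\ZF+\AC_\omega$, this consequence of determinacy is therefore much weaker in consistency strength than a Woodin cardinal. Moreover, $\omega_1$ can be a strong partition cardinal and the only measurable cardinal, which is impossible under Dependent Choice. In the other direction, the relation implies that there is an inner model with $o(\kappa)=\kappa^{++}$.
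\end{abstract}
\maketitle

\section{Introduction}
In this paper we obtain a strong partition cardinal by forcing over a model of $\ZFC$. Starting from a $(\kappa+2)$-strong cardinal $\kappa$, we construct a symmetric extension in which $\kappa=\omega_1$, countable choice holds, and $\omega_1\to(\omega_1)^{\omega_1}_2$ (Theorem~\ref{thm:main}). We can arrange that $\omega_1$ is the only measurable cardinal of this model. The hypothesis is not far from optimal, since $o(\kappa)=\kappa^{++}$ is a lower bound (Theorem~\ref{thm:lower}). Dependent Choice fails in the model, and we make no claim about the strength of the relation over $\ZF+\DC$.

Jech \cite{Jech68} showed that $\omega_1$ can be measurable. Hayut and Karagila \cite{HK}, later joined by Gitik \cite{GHK}, studied how small a measurable cardinal can be without choice, and what this costs in consistency strength. We address these questions for the strong partition property. Martin proved it for $\omega_1$ from $\AD$ (see \cite[\S28]{Kanamori} and \cite{Chan}), and Kechris and Woodin \cite{KW} proved that in $L(\mathbb R)$ determinacy is equivalent to the existence of unboundedly many strong partition cardinals below $\Theta$. As far as we know, all previous models with a strong partition cardinal were derived from determinacy. Forcing has produced fragments of the property. Mitchell \cite{Mitchell82} used Radin forcing \cite{Radin} to make the club filter on $\omega_1$ an ultrafilter, and an unpublished argument attributed to Woodin gives $\omega_1\to(\omega_1)^\alpha_2$ for countable $\alpha$.

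In the models of \cite{Jech68} and \cite{HK}, every subset of $\kappa$ is added by a forcing of size less than $\kappa$. This keeps the stationary sets of the ground model stationary, so it cannot work here. In \cite{GHK}, every subset of $\kappa$ is added by a small forcing over one Radin extension. We use a directed system of Radin extensions instead. Our variant of Radin forcing adds a set of ordinals, and every unbounded subset of this set in the extension is again generic. This lets us follow Mathias's proof \cite{Mathias} of $\omega\to(\omega)^\omega_2$ in Solovay's model. The homogeneity of the L\'evy collapse is replaced by an amalgamation theorem, which is the main new step. The genericity criterion and the use of repeat points are adapted from \cite{Radin,Mitchell82} (see also \cite{Gitik}), and the idea of obtaining homogeneity by amalgamation is familiar from Shelah's \cite{Shelah}.

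\section{Technical preliminaries}
We write $\kappa\to(\kappa)^\alpha_I$ if for every $f\colon[\kappa]^\alpha\to I$ there is $Z\in[\kappa]^\kappa$ such that $f$ is constant on $[Z]^\alpha$, the set of subsets of $Z$ of order type $\alpha$. An uncountable $\kappa$ is a \textit{strong partition cardinal} if $\kappa\to(\kappa)^\kappa_2$. We denote countable choice by $\AC_\omega$.

\begin{theorem}[Kleinberg \cite{Kleinberg70,Kleinberg77}]\label{thm:kleinberg}
Assume $\ZF$ and $\omega_1\to(\omega_1)^{\omega_1}_2$. Then the club filter on $\omega_1$ is a normal measure. If $\DC$ holds as well, then there is a measurable cardinal above $\omega_1$.
\end{theorem}

Until \S\ref{sec:lower}, $V$ is a model of $\ZFC$ in which $\kappa$ is $(\kappa+2)$-strong. That is, there is an elementary $j\colon V\to M$ with critical point $\kappa$ and $V_{\kappa+2}\subseteq M$. Let $\lambda=2^{2^\kappa}$, and let $G\subseteq\Col(\omega,\lambda)$ be $V$-generic. The sets of ordinals and the $V$-generic filters that we consider range over $V[G]$. The notation $V_\alpha$ always refers to $V$. Unless we say otherwise, forcing notions, names, embeddings, and the filters and large sets derived from embeddings all belong to $V$.

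For a set $H$ of non-zero ordinals, $\cl(H)$ is $H$ together with its limit points. For $\alpha>0$ we define the \textit{rank} $r_H(\alpha)$ by recursion. It is the least $r$ such that, for some $\xi<\alpha$, every $\eta\in H\cap(\xi,\alpha)$ has $r_H(\eta)<r$. On $H$ this is the Cantor--Bendixson rank. If $r\leq r_H(\alpha)$ and $\xi<\alpha$, then the least $\eta\in H\cup\{\alpha\}$ above $\xi$ with $r_H(\eta)\geq r$ has rank exactly $r$. In particular, for $r<r_H(\alpha)$ the points of $H$ of rank $r$ are cofinal in $\alpha$.

\subsection{Labels}
Fix a hereditarily finite set $*$ which is not an ordinal. The letters $v,w,\sigma$ range over triples $w=(\alpha_w,F_w,e_w)$. Here $\alpha_w$ is inaccessible, $F_w$ is a possibly improper filter on $V_{\alpha_w}$, and $e_w\in\alpha_w\cup\{*\}$ is called the \textit{flag}. A set is \textit{$F$-null} if its complement is in $F$, and \textit{$F$-positive} otherwise.

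An \textit{embedding at $\alpha$} is an elementary $\iota\colon V_{\alpha+1}\to N$ with critical point $\alpha$, where $N$ is a transitive set. Note that $\iota(V_\alpha)$ is a transitive model of $\ZFC$ which contains $V_{\alpha+1}$. Every $\sigma\in N$ with $\alpha_\sigma=\alpha$ defines an $\alpha$-complete ultrafilter $U(\sigma)=\{A\subseteq V_\alpha\mid\sigma\in\iota(A)\}$. Applying $\iota$ gives the following.
\begin{enumerate}
\item[(U1)] $U(\sigma)$ contains $\{w\mid\alpha_w>\xi,\ e_w=e_\sigma\}$ for every $\xi<\alpha$. It is closed under the diagonal intersections $\{w\mid w\in A_x\text{ for all }x\in V_{\alpha_w}\}$.
\item[(U2)] $A\in F_\sigma$ if and only if $\{w\mid A\cap V_{\alpha_w}\in F_w\}\in U(\sigma)$.
\item[(U3)] Given sets $B_w\subseteq V_{\alpha_w}$, there is $B\subseteq V_\alpha$ such that $B_w=B\cap V_{\alpha_w}$ for $U(\sigma)$-almost all $w$.
\end{enumerate}

\begin{definition}
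Given $\iota$, we define $\sigma_\beta=(\alpha,F_\beta,e_\beta)$ and $U_\beta=U(\sigma_\beta)$ by recursion. Let $F_0=\power(V_\alpha)$ and $e_0=0$. For $\beta>0$ let $F_\beta=\bigcap_{\gamma<\beta}U_\gamma$. We stop if $F_\beta\notin N$, or if every ordinal below $\alpha$ has already been used as a flag. Otherwise, let $\sigma^*_\beta=(\alpha,F_\beta,*)$ and
\[
e_\beta=\begin{cases}*&\text{if }F_\beta\nsubseteq U(\sigma^*_\beta),\\ \text{the least ordinal not in }\{e_\gamma\mid\gamma<\beta\}&\text{if }F_\beta\subseteq U(\sigma_\beta^*).\end{cases}
\]
The \textit{labels of $\iota$} are the triples $\sigma_\beta$ and $\sigma^*_\beta$ so defined.
\end{definition}

Thus a new flag is used at each repeat point. We always have $F_\beta\nsubseteq U_\beta$, since $\{w\mid e_w\neq e_\beta\}\in F_\beta\setminus U_\beta$ when $e_\beta$ is an ordinal. For $B\subseteq V_\alpha$ let
\[E_B=\{w\in V_\alpha\setminus B\mid B\cap V_{\alpha_w}\in F_w\}.\]
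By (U2),
\begin{equation}\label{eq:atom}
E_B\in U_\gamma\iff B\in F_\gamma\setminus U_\gamma\iff\gamma\text{ is least such that }B\notin U_\gamma.
\end{equation}

If $w$ is $\sigma_\beta$ or $\sigma^*_\beta$, its set of \textit{restrictions} is
\[\Res(w)=\{w\}\cup\{\sigma_\gamma\mid\gamma<\beta\}\cup\{\sigma^*_\gamma\mid0<\gamma\leq\beta\}.\]
By \eqref{eq:atom}, the $U_\gamma$ for $\gamma<\beta$ are exactly the filters $\{A\mid E_B\setminus A\text{ is }F_\beta\text{-null}\}$ for $B\notin F_\beta$. By (U1) and (U2), $U_\gamma$ determines $\sigma_\gamma$. So $\Res(w)$ is computed from $w$ and $V_{\alpha+1}$ by an absolute formula. In particular it does not depend on $\iota$, and $N$ computes it correctly. We write $A^*=\{w\in A\mid\Res(w)\subseteq A\}$.

\begin{lemma}\label{lem:star}
If $A\in F_\beta$, then $A^*\in F_\beta$.
\end{lemma}
\begin{proof}
It is enough to see that $\sigma_\gamma,\sigma^*_\gamma\in\iota(A)$ for all $\gamma<\beta$. This is clear for $\sigma_\gamma$. If $\sigma_\gamma^*\neq\sigma_\gamma$, then $A\in F_\gamma\subseteq U(\sigma^*_\gamma)$.
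\end{proof}

Let $\Lambda^0$ be the class of labels of all embeddings, let $\Lambda^{k+1}=\{w\in\Lambda^k\mid\Lambda^k\cap V_{\alpha_w}\in F_w\}$, and let $\Lambda=\bigcap_{k<\omega}\Lambda^k$. By countable completeness, $w\in\Lambda$ if and only if $w\in\Lambda^0$ and $\Lambda\cap V_{\alpha_w}\in F_w$. It follows that $\Lambda$ is closed under restrictions. A \textit{$\Lambda$-filter at $\alpha$} is a filter $F_w$ with $w\in\Lambda$ and $\alpha_w=\alpha$.

\begin{proposition}
There is an embedding at $\kappa$ which uses every ordinal below $\kappa$ as a flag, and all of whose labels are in $\Lambda$.
\end{proposition}
\begin{proof}
Take $j\restriction V_{\kappa+1}$. Every $F_\beta$ is in $M$, so the recursion stops only when the flags run out. The $F_\beta$ are strictly decreasing, so this happens before $(2^\kappa)^+$.

Take an elementary substructure of $j(V_{\kappa+1})$ of size $2^\kappa$ containing $j``V_{\kappa+1}$, $V_{\kappa+1}$ and all the labels, and collapse it. This gives an embedding at $\kappa$ with the same labels. It is coded by a subset of $V_{\kappa+1}$, so it is in $M$. Hence every label is in $j(\Lambda^0\cap V_\kappa)$.

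If every label is in $j(\Lambda^k\cap V_\kappa)$, then $\Lambda^k\cap V_\kappa$ is in every $F_\beta$, and so every label is in $j(\Lambda^{k+1}\cap V_\kappa)$. By induction, $\Lambda\cap V_\kappa$ is in every $F_\beta$.
\end{proof}

We fix this embedding. For $n<\kappa$ let $\rho_n$ be the index with $e_{\rho_n}=n$. We stress that $n$ may be infinite. Let $\cF_n=F_{\rho_n}$, let $\cF$ be the intersection of all the $U_\beta$, and let
\[\Lambda_n=\{w\in\Lambda\cap V_\kappa\mid e_w\neq n\text{ and }\{v\in V_{\alpha_w}\mid e_v=n\}\text{ is }F_w\text{-null}\}.\]
Then $\Lambda_n\in U_\beta$ if and only if $\beta<\rho_n$. Therefore
\begin{equation}\label{eq:large}
\{w\mid(e_w=n\to w\in P)\text{ and }(w\in\Lambda_n\to w\in B)\}\in\cF\quad\text{for }P\in U_{\rho_n},\ B\in\cF_n.
\end{equation}

\subsection{A Radin forcing which adds a set of ordinals}
Let $H\subseteq\kappa\setminus\{0\}$ be in $V[G]$. We define by recursion
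\[F^H_\alpha=\{A\in V_{\alpha+1}\mid\exists\xi<\alpha\ \forall\eta\in\cl(H)\cap(\xi,\alpha)\ w^H_\eta\in A\}.\]
Here $w^H_\eta$, the \textit{label of $H$ at $\eta\in\cl(H)$}, is $(\eta,F^H_\eta,r_H(\eta))$ if $\eta\in H$, and $(\eta,F^H_\eta,*)$ otherwise. Ranks and labels are local: those above $\xi$ depend only on $H\setminus(\xi+1)$.

We call $H$ \textit{good} if all its labels below $\kappa$ are in $\Lambda$, and in particular in $V$. For a $\Lambda$-filter $F$ at $\alpha\leq\kappa$, let $\cX(F)$ be the set of $H\subseteq\alpha$ whose labels below $\alpha$ are in $\Lambda$ and which satisfy $F^H_\alpha=F$. By the labels of such an $H$ we mean those below $\alpha$. By (U1), the ordinal flags which occur cofinally in a set $H\in\cX(F_\beta)$ are those used before stage $\beta$, and eventually no other ordinal flag occurs. So
\begin{equation}\label{eq:rank}
\text{if }H\in\cX(F_\beta)\text{ and }e_\beta\neq*,\text{ then }r_H(\alpha)=e_\beta.
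\end{equation}

A \textit{stem} is a sequence $s=\tup{(w_l,B_l)\mid l<k}$ with $k<\omega$, $w_l\in\Lambda$, $B_l\in F_{w_l}$, and the $\alpha_{w_l}$ increasing. It \textit{ends at} $\alpha_{w_{k-1}}$, or at $0$ if it is empty. The conditions of $\RR(F)$ are the sequences $s\cat A$, where $s\in V_\alpha$ is a stem and $A\in F$. We write $A$ for the condition with an empty stem.

To describe the order, put $B_k=A$ and $\alpha_{w_k}=\alpha$. An extension may shrink the sets $B_l$, and may insert finitely many new pairs $(w,B)$. Each new pair must satisfy $w\in B_l$ and $B\subseteq B_l$ for the original set $B_l$, where $l$ is least with $\alpha_w<\alpha_{w_l}$. We identify the stems whose last label is $v$ with the conditions of $\RR(F_v)$.

Let $[s\cat A]$ be the set of $H\in\cX(F)$ such that each $w_l$ is a label of $H$ and, for each $l\leq k$, the labels of $H$ strictly between $\alpha_{w_{l-1}}$ and $\alpha_{w_l}$ are in $B_l$ (where $\alpha_{w_{-1}}=0$). Let $G_H$ be the set of conditions $s\cat A$ with $H\in[s\cat A]$. This is a filter. Indeed, two of its members have a common extension in $G_H$, obtained by merging the stems and intersecting the sets that govern each interval.

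\begin{lemma}\label{lem:exist}
Every $V$-generic filter for $\RR(F)$ is $G_H$ for some $H\in\cX(F)$. In particular, every $[s\cat A]$ is non-empty.
\end{lemma}
\begin{proof}
Consider the labels $w$ that occur in the filter, and let $C$ be the set of their ordinals. If $\xi\in\alpha\setminus C$, then by density some condition in the filter has removed all labels with ordinal at most $\xi$ from the set governing $\xi$. So $C$ is closed in $\alpha$.

By (U2), $F_{w_l}$-almost every $w$ can be inserted below $w_l$, together with the set $B_l\cap V_{\alpha_w}$. By density, then, a set is in $F_w$ exactly when it contains a final segment of the labels which occur below $\alpha_w$. The same holds for $F$ at $\alpha$.

Let $H=\{\alpha_w\in C\mid e_w\neq*\}$. If $e_w=*$, then the labels with flag $0$ are $F_w$-positive, so $\alpha_w$ is a limit point of $H$. Hence $\cl(H)\cap\alpha=C$. By induction and \eqref{eq:rank}, $w^H_{\alpha_w}=w$ for every $w$ that occurs. So the generic filter is contained in $G_H$, and therefore equals it.
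\end{proof}

For $H\in\cX(F)$ and $A\in F$, an \textit{$A$-point} of $H$ is an $\eta\in(\cl(H)\cap\alpha)\cup\{0\}$ such that all labels of $H$ above $\eta$ are in $A$. Such points exist, and every larger member of $\cl(H)\cap\alpha$ is again an $A$-point. The next lemma is our form of Mitchell's genericity criterion and of the Prikry property.

\begin{lemma}\label{lem:prikry}
Let $F$ be a $\Lambda$-filter at $\alpha$.
\begin{enumerate}
\item $G_H$ is $V$-generic for every $H\in\cX(F)$.
\item For every sentence $\varphi$ of the forcing language there is $A\in F$ with the following property. If $\eta$ is an $A$-point of $H\in\cX(F)$, then there is a stem $s$ ending at $\eta$ such that $H\in[s\cat A]$ and $s\cat A$ decides $\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\alpha$. Write $F=F_\beta$ for some embedding at $\alpha$, and let $D=D_0\cup D_1$ be a dense open subset of $\RR(F)$. We generate a set $S$ of stems in transfinitely many stages. We start with those $s$ for which some $s\cat A$ is in $D$. Later we add $s$ whenever, for an $F$-positive set of $w$, some $s\cat(w,B_w)$ has already been added.

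We claim that for each $s\in S$ there are $A_s\in F$ and $\varepsilon_s<2$ such that $G_H$ meets $D_{\varepsilon_s}$ for all $H\in[s\cat A_s]$. This is clear at the first stage. At a later stage, the positive set belongs to some $U_\gamma$ with $\gamma<\beta$. By (U2) and (U3), it has a subset $P\in U_\gamma$ on which $\varepsilon_{s\cat(w,B_w)}$ has a constant value $\varepsilon_s$, and on which $B\cap V_{\alpha_w}\subseteq B_w$ for a fixed $B\in F_\gamma$. Since $F_\gamma\nsubseteq U_\gamma$, we may shrink $B$ so that $B\notin U_\gamma$. By \eqref{eq:atom}, $E_B\setminus P$ is $F$-null. So
\[A_s=\{v\notin E_B\setminus P\mid v\in A_{s\cat(w,B_w)}\text{ for all }w\in P\cap V_{\alpha_v}\}\in F.\]
Let $H\in[s\cat A_s]$. As $B\notin F$, there is a first label $w$ of $H$ beyond $s$ which is not in $B$. Then $w\in E_B$, so $w\in P$, and $H\in[s\cat(w,B_w)\cat A_{s\cat(w,B_w)}]$. This proves the claim.

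For $s\notin S$, let $A_s\in F$ be the set of $w$ such that no $s\cat(w,B)$ is in $S$. Let $A$ be the diagonal intersection of all the $A_s$. Given any stem $s$, extend $s\cat A$ into $D$. Write the new stem as $s'\cat(w_1,B_1)\cat\cdots\cat(w_k,B_k)$, where $s'$ ends where $s$ does. If $s'\notin S$, then the choice of $A$ shows inductively that no longer initial segment of the new stem is in $S$. This is absurd, so $s'\in S$. Thus $S$ contains the empty stem and is dense in every $\RR(F_v)$.

Now let $\eta$ be an $A$-point of $H$. By the induction hypothesis applied to $H\cap\eta$, or trivially if $\eta=0$, there is $s\in S$ ending at $\eta$ with $H\in[s\cat A]\subseteq[s\cat A_s]$. So $G_H$ meets $D$, which proves (1). For (2), let $D_0$ and $D_1$ consist of the conditions forcing $\varphi$ and $\neg\varphi$ respectively. Then $s\cat A$ decides $\varphi$, by the claim and Lemma~\ref{lem:exist}.
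\end{proof}

We say that $H$ \textit{lies above} a forcing $\QQ$ if $\QQ\in V_\eta$ for all $\eta\in H$. In the rest of this section, $\QQ\in V_\alpha$ is a forcing and $g\subseteq\QQ$ is $V$-generic.

\begin{corollary}\label{cor:bounded}
If $H\in\cX(F)$ lies above $\QQ$, then $g\times G_H$ is $V$-generic. For $\eta\in\cl(H)\cap\alpha$, every subset of $\eta$ in $V[g][H]$ is in $V[g][H\cap\eta]$.
\end{corollary}
\begin{proof}
Let $Y\in V[H]$ be a subset of some $\delta<\alpha$. Intersect the sets given by Lemma~\ref{lem:prikry} for the sentences $\xi\in\dot Y$, $\xi<\delta$, and call the result $A$. If $\eta'$ is an $A$-point of $H$, then $Y\in V[H\cap\eta']$. If $\eta'>\delta$, we repeat the argument at $\eta'$. After finitely many steps we have $Y\in V[H\cap\eta']$ with $\eta'\leq\delta$.

In particular $V[H]$ has no new subsets of $\QQ$, so $g$ is $V[H]$-generic. For the second assertion, note that a nice $\QQ$-name for a subset of $\eta$ is coded by a subset of $\eta$.
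\end{proof}

We can therefore \textit{cut} at $\eta\in\cl(H)\cap\alpha$. This replaces $\QQ$, $g$ and $H$ by $\QQ\times\RR(F^H_\eta)$, $g\times G_{H\cap\eta}$ and $H\setminus(\eta+1)$, and it does not change $V[g][H]$. By cutting at the end of a stem, we may assume that a given true statement is forced by a condition $(u,A)$ with an empty stem.

\begin{lemma}\label{lem:decide}
Consider the forcing $\QQ\times\RR(F)$, and sets $H,H'\in\cX(F)$ lying above $\QQ$.
\begin{enumerate}
\item For every sentence $\varphi$ there is $A\in F$, not depending on $g$ or $H$, with the following property. If $\eta$ is an $A$-point of $H$, then $\varphi$ is decided by some $(u,s\cat A)\in g\times G_H$ with $s$ ending at $\eta$. Consequently, if $\eta$ is also an $A$-point of $H'$ and $H\cap(\eta+1)=H'\cap(\eta+1)$, then $\varphi$ has the same truth value for $(g,H)$ and $(g,H')$.
\item For every name $\tau$ for a subset of $\alpha$ there are $A\in F$ and a sequence $t$ of $\QQ\times\RR(F_v)$-names $t_v$, for $v\in\Lambda\cap V_\alpha$, such that $\tau^{g,H}\cap(\eta+1)=t(H,\eta)$ whenever $\eta>0$ is an $A$-point of $H$.
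\end{enumerate}
Here $t(H,\eta)$ denotes the interpretation of $t_{w^H_\eta}$ by $g\times G_{H\cap\eta}$. It depends only on $g$ and $H\cap(\eta+1)$.
\end{lemma}
\begin{proof}
For (1), apply Lemma~\ref{lem:prikry} to the sentences ``$u\Vdash_\QQ\varphi$'' and ``$u\Vdash_\QQ\neg\varphi$'' for all $u\in\QQ$, and intersect the resulting sets.

For (2), let $A_\xi$ be given by (1) for the sentence $\xi\in\tau$, and let $A$ be the diagonal intersection. An $A$-point $\eta$ is an $A_\xi$-point for all $\xi\leq\eta$. So we let $t_v$ name the set of $\xi\leq\alpha_v$ such that $(u,s\cat A_\xi)\Vdash\xi\in\tau$ for some $(u,s)$ in the generic filter.
\end{proof}

In case (1) we say that $A$ \textit{settles} $\varphi$, and in case (2) that $t$ \textit{reads} $\tau$ on $A$. We put $t(H,{<}\eta)=\bigcup\{t(H,\eta')\mid\eta'\in\cl(H)\cap\eta\}$.

\begin{lemma}[Reflection]\label{lem:reflect}
Let $\sigma=(\alpha,F,e)\in\Lambda$ be a label of $\iota$, with $F$ proper and $\Lambda\cap V_\alpha\in U(\sigma)$. Suppose that $t$ reads $\tau$ on $A\in F$, and that $\QQ\in V_{\alpha_w}$ for all $w\in A$. Let $Z\subseteq V_\alpha$, let $\varphi$ be absolute between transitive models of $\ZFC$, and suppose that
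\[(u,A)\Vdash\varphi(\tau,\alpha,V_{\alpha+1},\iota(Z)\cap V_{\alpha+\omega}).\]
Assume that $u\in g$.
\begin{enumerate}
\item For $U(\sigma)$-almost every $v=(\eta,F',e)$, every $K\in\cX(F')$ whose labels are in $A$ satisfies $\varphi(t(K,{<}\eta),\eta,V_{\eta+1},Z\cap V_{\eta+\omega})$.
\item If $e=*$ and $F\subseteq U(\sigma)$, then there are $K\in[A]$ and $\eta\in(\cl(K)\cap\alpha)\setminus K$ such that $\varphi(\tau^{g,K}\cap\eta,\eta,V_{\eta+1},Z\cap V_{\eta+\omega})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The condition $(u,A)$ forces that $\tau=t(\dot K,{<}\alpha)$, where $\dot K$ names the generic set. The model $\iota(V_\alpha)$ contains $t=\iota(t)\restriction V_\alpha$, and it computes $\RR(F)$ correctly from $\sigma$ and $\iota(\Lambda\cap V_\alpha)$. Every $V$-generic filter is generic over it. By absoluteness, $(u,A)$ forces $\varphi(t(\dot K,{<}\alpha),\dots)$ over $\iota(V_\alpha)$ as well.

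Let $P$ be the set of $v=(\eta,F',e)\in\Lambda\cap V_\alpha$ such that $A\cap V_\eta\in F'$ and $(u,A\cap V_\eta)$ forces $\varphi(t(\dot K,{<}\eta),\eta,V_{\eta+1},Z\cap V_{\eta+\omega})$ in $\QQ\times\RR(F')$. We have just shown that $\sigma\in\iota(P)$. Now (1) follows from Corollary~\ref{cor:bounded}. For (2), take $v\in P\cap A$ and $K\in[\tup{(v,A\cap V_\eta)}\cat A]$.
\end{proof}

\subsection{Generic sets and their subsets}
For $0<n<\kappa$ let $\RR_n=\RR(\cF_n)$, and let $\cG_n$ be the set of $H\in\cX(\cF_n)$ which have no point of rank $n$. So all points of such an $H$ have rank less than $n$, all its labels are in $\Lambda_n$, and $r_H(\kappa)=n$.

For $A\in\cF$, let $\cG_n(A)$ consist of the $H\in\cG_n$ whose labels are all in $A$. By Lemma~\ref{lem:exist}, it has members with arbitrarily large minimum. By \eqref{eq:large}, every set in $\cF_n$ agrees on $\Lambda_n$ with a set in $\cF$. So when we use Lemma~\ref{lem:decide} to compare members of $\cG_n$, or to read a name along them, we may take $A\in\cF$.

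\begin{proposition}\label{prop:regular}
If $H\in\cG_n$ lies above $\QQ$, then $\kappa$ is regular in $V[g][H]$.
\end{proposition}
\begin{proof}
Otherwise, after cutting, some $(u,A)$ with $u\in g$ forces that $\tau$ is unbounded in $\kappa$ and has order type $\delta<\kappa$. Shrink $A$ and apply Lemma~\ref{lem:reflect}(2) to $\sigma^*_{\rho_n}$. We get $K\in[A]$ such that a proper initial segment of $\tau^{g,K}$ has order type $\delta$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:subsets}
Let $L\in\cG_n$ lie above $\QQ$, and let $H\subseteq L$. Suppose that for every $\alpha\in H$ there is $\xi<\alpha$ with $H\cap(\xi,\alpha)\in V[g][L]$.
\begin{enumerate}
\item $w^H_\alpha\in\Res(w^L_\alpha)$ for all $\alpha\in\cl(H)\cap\kappa$. So $H$ is good, and if $L\in\cG_n(A^*)$, then all labels of $H$ below $\kappa$ are in $A$.
\item If $H\in V[g][L]$ is unbounded in $\kappa$, then $F^H_\kappa=\cF_r$, where $r=r_H(\kappa)$.
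\end{enumerate}
\end{theorem}
\begin{proof}
We argue by induction on $\alpha\in\cl(H)$. We treat (2) as the case $\alpha=\kappa$, with $\sigma_{\rho_n}$ in the role of $w^L_\kappa$. Fix an embedding $\iota$ which has $w^L_\alpha$ as a label, taking our fixed embedding if $\alpha=\kappa$. Write $F^L_\alpha=F_\beta$ and $T=F^H_\alpha$. If $H\cap\alpha$ is bounded in $\alpha$, then $w^H_\alpha=\sigma_0\in\Res(w^L_\alpha)$. So assume that it is unbounded.

We first show that $T=F_\gamma$ for some $0<\gamma\leq\beta$. By Lemma~\ref{lem:star} and the induction hypothesis, $F_\beta\subseteq T$. Suppose that $T\neq F_\beta$. Let $\gamma<\beta$ be least such that $T\nsubseteq U_\gamma$, so that $T\subseteq F_\gamma$, and fix $B\in T\setminus U_\gamma$.

Suppose that there is $A\in F_\gamma\setminus T$. We may assume that $A\subseteq B$. For every $\xi<\alpha$, the first label of $H$ above $\xi$ which is not in $A$ belongs to $E_A$. So $E_A$ is $T$-positive, and hence so is $E_A\cap B$. But by \eqref{eq:atom}, $E_A$ belongs to $U_\gamma$ and to no other $U_{\gamma'}$, while $B\notin U_\gamma$. So $E_A\cap B$ is $F_\beta$-null, contradicting $F_\beta\subseteq T$. Thus $T=F_\gamma$, and $\gamma>0$ because $T$ is proper.

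If $\alpha\in\kappa\setminus H$, then $w^H_\alpha=\sigma^*_\gamma$ and we are done. Otherwise $w^L_\alpha=\sigma_\beta$ has an ordinal flag, so $F_\beta\subseteq U(\sigma^*_\beta)$. It is enough to show that $F_\gamma\subseteq U(\sigma^*_\gamma)$. For then $e_\gamma=r_H(\alpha)$ by \eqref{eq:rank}, which gives (2) if $\alpha=\kappa$, and gives $w^H_\alpha=\sigma_\gamma$ if $\alpha<\kappa$.

So suppose that $B\in F_\gamma$ and $\sigma^*_\gamma\notin\iota(B)$. By Corollary~\ref{cor:bounded}, a final segment of $H\cap\alpha$ lies in $V[g][L\cap\alpha]$. After cutting, we find a name $\tau$ for such a final segment and a condition $(u,A)\in\QQ\times\RR(F_\beta)$, with $u\in g$, which forces that $\tau\subseteq\dot K$, that $F^\tau_\alpha=F_\gamma$, and that all labels of $\tau$ below $\alpha$ are in $B$. In particular it forces
\[\tau\text{ is unbounded in }\alpha\text{ and }(\alpha,F^\tau_\alpha,*)\notin\iota(B).\]
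Shrink $A$ and apply Lemma~\ref{lem:reflect}(2) to $\sigma^*_\beta$. We get $K\in[A]$ and $\eta\in\alpha\setminus K$ such that $Y=\tau^{g,K}$ is unbounded in $\eta$ and $(\eta,F^Y_\eta,*)\notin B$. As $Y\subseteq K$, we have $\eta\notin Y$. So this triple is the label of $Y$ at $\eta$, which is a contradiction.
\end{proof}

\section{Small strong partition cardinals}
Our model is generated by a generic directed system of the extensions $V[g][H]$. In $V[G]$, let $\PP$ be the set of pairs $p=(g,H)$ such that $g$ is $V$-generic for some $\QQ\in V_\kappa$, and $H$ is a member of some $\cG_n$ lying above $\QQ$. We regard $\QQ$ as part of the data of $g$. Write $V[p]=V[g][H]$, and write $\tau^p$ for $\tau^{g,H}$. We preorder $\PP$ by
\[(g',H')\leq(g,H)\iff g,H\in V[g'][H']\text{ and }H\setminus H'\text{ is bounded in }\kappa.\]

Let $N$ be one of the models $V[p]$ or $V[g]$. Then $V[G]$ is a $\Col(\omega,\lambda)$-generic extension of $N$, by the factor lemma for the collapse \cite[Chapter~26]{Jech03}. Also, $V$ is definable in each of its generic extensions from a parameter in $V$ \cite{Laver}, so our formulas may refer to it. The homogeneity of the collapse now gives the following principle.
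\begin{enumerate}
\item[$(\dagger)$] Truth in $V[G]$ of a formula with parameters in $N$ is uniformly definable in $N$. In particular, a statement about $V[G]$ whose parameters are $p$ and members of $V$ is expressed by a sentence of the forcing language of $\QQ\times\RR_n$, and so some $A\in\cF$ settles it.
\end{enumerate}

\subsection{Amalgamation}
\begin{theorem}\label{thm:amalgam}
Work in $V[G]$. Let $p\in\PP$ and $z\in V$, and suppose that for every $k<\omega$ there is $q\leq p$ such that $\varphi(k,z,p,q)$. Then there are $q^*\in\PP$ and a sequence $\tup{q_k\mid k<\omega}\in V[q^*]$ such that $q^*\leq q_k\leq p$ and $\varphi(k,z,p,q_k)$ for all $k$.
\end{theorem}

The point is that a name for a subset of the generic set can be steered, so that it takes a value prescribed in advance. Let $0<m,d<\kappa$. For $L\in\cG_{(d+1)\cdot m+d}$ define
\[\pi_d(L)=\{\eta\in L\mid r_L(\eta)=(d+1)\cdot i+d\text{ for some }i\}.\]
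By induction on $\eta\leq\kappa$,
\begin{equation}\label{eq:pi}
\text{if }r_L(\eta)=(d+1)\cdot i+c\text{ with }c\leq d,\text{ then }r_{\pi_d(L)}(\eta)=i.
\end{equation}
So $\pi_d(L)\in\cG_m$, by Theorem~\ref{thm:subsets}.

\begin{lemma}\label{lem:steer}
Let $g$ be $V$-generic for $\QQ\in V_\kappa$, let $0<n\leq d$, let $\tau$ be a $\QQ\times\RR_n$-name, and let $A\in\cF$. Suppose that $\tau^{g,K}\subseteq K$ and $\tau^{g,K}\in\cG_m$ for every $K\in\cG_n(A)$ lying above $\QQ$. Then there is $A'\in\cF$ such that for every $L\in\cG_{(d+1)\cdot m+d}(A')$ there is $K\subseteq L$ with
\[K\in\cG_n(A)\cap V[g][L]\quad\text{and}\quad\tau^{g,K}=\pi_d(L).\]
\end{lemma}
\begin{proof}
Shrink $A$ so that $\QQ,m,d\in V_{\alpha_w}$ for all $w\in A$, and so that some $t$ reads $\tau$ on $A$. Write $K[\eta]=(K\cap\eta)\cup\{\eta\}$. When this set is good and lies above $\QQ$, write $t(K[\eta])$ for $t(K[\eta],\eta)$, and let
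\[\val(K[\eta])=(\varepsilon,\min\{m,r_{t(K[\eta])}(\eta)\}),\]
where $\varepsilon=1$ if $\eta\in t(K[\eta])$ and $\varepsilon=0$ otherwise.

We first find $A_1\subseteq A$ in $\cF$ such that the following hold for every set $K$ with no point of rank $n$.
\begin{enumerate}
\item[(a)] If the labels of $K[\eta]$ are in $A_1$ and $r_K(\eta)=n$, then $r_{t(K,{<}\eta)}(\eta)=m$.
\item[(b)] Suppose that $\eta<\eta'$, the labels of $K[\eta]$ and of $K[\eta']$ are in $A_1$, $r_K(\eta)=r_K(\eta')=r<n$, and $K$ has no point of rank $r$ in $[\eta,\eta')$. Then $\val(K[\eta])=\val(K[\eta'])$.
\end{enumerate}

For some $u\in g$, the condition $(u,A\cap\Lambda_n)$ forces $r_\tau(\kappa)=m$. Apply Lemma~\ref{lem:reflect}(1) to $\sigma_{\rho_n}$. By \eqref{eq:large} we can require every label in $A_1$ with flag $n$ to lie in the resulting set. This gives (a).

For (b), fix $r<n$. For each $w\in A\cap\Lambda$ with flag $r$, the name $t_w$ yields a $\QQ\times\RR(F_w)$-name $\dot a_w$ for $\val$. It has fewer than $\alpha_w$ possible values $a$, so some $B_w\in F_w$ settles all the sentences $\dot a_w=a$. Let
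\[S_w=\{(u,s,a)\mid(u,s\cat B_w)\Vdash\dot a_w=a\}\subseteq V_{\alpha_w}.\]
By (U2) and (U3), there are $B\in\cF_r$ and $S\subseteq V_\kappa$ such that $B_w=B\cap V_{\alpha_w}$ and $S_w=S\cap V_{\alpha_w}$ for $U_{\rho_r}$-almost all $w$. By \eqref{eq:large} we can require that this holds for every $w\in A_1$ with flag $r$, and that $A_1\cap\Lambda_r\subseteq B$. We do so for all $r<n$.

Now let $K,\eta,\eta'$ be as in (b), and let $w,w'$ be the last labels of $K[\eta]$ and $K[\eta']$. Choose $\xi\in\cl(K)\cup\{0\}$ below $\eta$ such that $K$ has no point of rank $r$ in $(\xi,\eta')$. The labels of $K$ in that interval are in $A_1\cap\Lambda_r\subseteq B$. By the choice of $B_w$, there is $(u,s,a)\in S_w$ with $u\in g$, $s$ ending at $\xi$, and $K\cap\eta\in[s\cat B_w]$. Then also $(u,s,a)\in S_{w'}$ and $K\cap\eta'\in[s\cat B_{w'}]$. So both values are $a$, which proves (b).

\smallskip
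Let $A'=A_1^*$, let $L$ be as in the statement, and let $X=\pi_d(L)$. In $V[g][L]$ we define $K\subseteq L$ by recursion. For $\eta\in L$,
\[\eta\in K\iff r_K(\eta)<n\text{ and }\big(\eta\in t(K[\eta])\leftrightarrow\eta\in X\big).\]
By Theorem~\ref{thm:subsets}, every subset of $L$ in $V[g][L]$ is good and has its labels in $A_1$. So the recursion makes sense, and (a) and (b) apply at all points of $L$.

Each $K\cap(\eta+1)$, and each $K[\eta]$ with $\eta\in L$ and $r_K(\eta)<n$, can be continued above $\eta$ to a member of $\cG_n(A)$. On such a continuation $t$ reads $\tau$. It follows that $t(K,\eta)=X\cap K\cap(\eta+1)$ for $\eta\in\cl(K)\cap\kappa$. It also follows that if $\eta\in L$ and $r_K(\eta)<n$, then $t(K[\eta])\cap\eta=X\cap K\cap\eta$, and $t(K[\eta])$ has no point of rank $m$.

It remains to prove that $X\subseteq K$ and $r_K(\kappa)=n$. For then $K\in\cG_n(A)$ by Theorem~\ref{thm:subsets}, and $\tau^{g,K}=X\cap K=X$.

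Let $\alpha$ be the least member of $X\setminus K$, or $\kappa$ if there is none. Put $i=r_X(\alpha)$ and $r=r_K(\alpha)\leq n$. In both cases $r_L(\alpha)=(d+1)\cdot i+d$, and $i=m$ exactly when $\alpha=\kappa$. If $r=n$ and $\alpha<\kappa$, then (a) gives $i=m$, which is impossible. So it is enough to derive a contradiction from $r<n$.

Fix $\xi<\alpha$ such that $(\xi,\alpha)$ contains no point of $K$ of rank $\geq r$ and no point of $X$ of rank $\geq i$. Call $\eta\in L\cap(\xi,\alpha)$ \textit{spare} if $r_L(\eta)=(d+1)\cdot i+c$ for some $c<d$. Such an $\eta$ is not in $X$, and $r_X(\eta)=i$ by \eqref{eq:pi}. If all spare points were in $K$, then by induction on $c$ they would satisfy $r_K(\eta)\geq c$. This would give $r\geq d\geq n$.

So some spare $\eta$ is not in $K$. Let $r'=r_K(\eta)$, and note that $r'\leq r<n$. Since $\eta$ was rejected and $\eta\notin X$, we have $\eta\in t(K[\eta])$. Its rank in $t(K[\eta])$ is $i$. Hence $i<m$, so $\alpha<\kappa$, and $\val(K[\eta])=(1,i)$.

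Let $\eta'$ be the least member of $K\cup\{\alpha\}$ above $\eta$ with $r_K(\eta')\geq r'$. Then $\eta'\leq\alpha$ and $r_K(\eta')=r'$, so $\val(K[\eta'])=(1,i)$ by (b). If $\eta'=\alpha$, then the recursion puts $\alpha$ into $K$, contrary to the choice of $\alpha$. If $\eta'<\alpha$, then $\eta'\in K$ and $\eta'\in t(K[\eta'])$. So $\eta'$ is a point of $X$ of rank $i$, contrary to the choice of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amalgam}]
Let $p=(g,X)$ with $X\in\cG_m$. The conclusion of the theorem is a statement $\Psi(p)$ about $V[G]$, so by $(\dagger)$ some $A_\Psi\in\cF$ settles it. We will prove $\Psi(g,X')$ for some $X'\in\cG_m$ which agrees with $X$ up to and including a common $A_\Psi$-point. By Lemma~\ref{lem:decide} this suffices.

For $\eta\in X$, a \textit{witness for $k$ at $\eta$} is a tuple $(h,J,n,\tau,A)$ of the following kind. The filter $h$ is $V$-generic for some $\QQ'\in V_\eta$, we have $\eta\in J\subseteq\eta+1$ and $0<n<\kappa$, $\tau$ is a $\QQ'\times\RR_n$-name, and $A\in\cF$. Moreover, for every $K\in\cG_n(A)$ with $\min K>\eta$, we require that $J\cup K\in\cG_n$, that $q=(h,J\cup K)\in\PP$, and that $X'=\tau^q$ satisfies
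\begin{gather*}
X'\in\cG_m,\qquad X'\cap(\eta+1)=X\cap(\eta+1),\qquad X'\setminus(\eta+1)\subseteq K,\\
q\leq(g,X'),\qquad\varphi(k,z,(g,X'),q).
\end{gather*}
Apart from parameters in $V$, this notion depends on $p$ only through $y=(g,X\cap\eta)$.

For each $k$ there are witnesses at all sufficiently large $\eta\in X$. To see this, take $q=(h,H)\leq p$ with $\varphi(k,z,p,q)$, say with $H\in\cG_n$. Take names $\tau$ and $\dot g$ for $X$ and $g$, coding $g$ as a bounded subset of $\kappa$, and take $\xi$ with $X\setminus\xi\subseteq H$. Choose $A\in\cF$ on which both names are read, and which settles the statement
\[\tau\in\cG_m,\quad\tau\setminus\xi\subseteq\dot H,\quad(\dot g,\tau)\in\PP,\quad\text{and}\quad\varphi(k,z,(\dot g,\tau),(\dot h,\dot H)).\]
By Lemma~\ref{lem:decide}, $(h,H\cap(\eta+1),n,\tau,A)$ is a witness for all large $\eta\in X$.

By $(\dagger)$, the sequence of least thresholds belongs to $V[p]$. It is bounded in $\kappa$ by Proposition~\ref{prop:regular}. So we can fix an $A_\Psi$-point $\eta\in X$ at which every $k$ has a witness.

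Next we find witnesses for all $k$ in a single small extension. Let $\mu=(2^\eta)^V$. If $(h,J,n,\tau,A)$ is a witness, then $V[h][J]$ is a generic extension of $V$ by a forcing of size at most $\mu$, and it contains $y$ by Corollary~\ref{cor:bounded}. So a further extension of it by $\Col(\omega,\mu)$ is a $\Col(\omega,\mu)$-extension of $V[y]$. By $(\dagger)$ and the homogeneity of the collapse, every $\Col(\omega,\mu)$-extension of $V[y]$ inside $V[G]$ contains a witness for every $k$.

Fix one such extension. It has the form $V[g^*]$, where $g^*$ is generic for some $\QQ^*\in V_\kappa$ of rank above $\eta$. In $V[g^*]$ choose a sequence of witnesses $(h_k,J_k,n_k,\tau_k,A_k)$, and let $d<\kappa$ bound the $n_k$.

For each $k$, the map $K\mapsto\tau_k^{h_k,J_k\cup K}\setminus(\eta+1)$ is given by a $\QQ^*\times\RR_{n_k}$-name. Together with $g^*$ and $A_k$, this name satisfies the hypothesis of Lemma~\ref{lem:steer}. By $(\dagger)$, the resulting sets $A'_k$ can be chosen in $V[g^*]$. As $|\QQ^*|<\kappa$, there is $A'\in\cF$ contained in $A_\Psi^*$ and in every $A'_k$.

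Take $L\in\cG_{(d+1)\cdot m+d}(A')$ lying above $\QQ^*$. In $V[g^*][L]$ choose sets $K_k\subseteq L$ as in Lemma~\ref{lem:steer}, and put
\[X'=(X\cap(\eta+1))\cup\pi_d(L),\qquad q_k=(h_k,J_k\cup K_k),\qquad q^*=(g^*,L).\]
Then $\tau_k^{q_k}=X'$ for all $k$. So $q^*\leq q_k\leq(g,X')$ and $\varphi(k,z,(g,X'),q_k)$, and the sequence of the $q_k$ is in $V[q^*]$. This is $\Psi(g,X')$. Finally, $\eta$ is an $A_\Psi$-point of $X'$ by Theorem~\ref{thm:subsets}.
\end{proof}

\subsection{The first uncountable cardinal}
\begin{theorem}\label{thm:main}
Let $\kappa$ be $(\kappa+2)$-strong. There is a symmetric extension satisfying $\ZF+\AC_\omega$ in which $\kappa=\omega_1$ and $\omega_1\to(\omega_1)^{\omega_1}_{\power(\omega)}$.
\end{theorem}

Let $\Gamma\subseteq\PP$ be $V[G]$-generic. Let $W$ be the class of sets which are hereditarily definable in $V[G][\Gamma]$ from $\Gamma$ and a parameter in $\bigcup_{p\in\Gamma}V[p]$. This class of parameters is closed under pairs, and it is definable from $\Gamma$ and a member of $V$. So $W$ is a transitive model of $\ZF$ containing each $V[p]$, by the usual argument for $\HOD$. In fact $W=\HOD_{V(\Gamma)}^{V[G][\Gamma]}$, which is a symmetric extension of $V$ by Grigorieff's characterisation \cite{Grigorieff}.

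By reflection, there is a single operation $b\mapsto\Delta(b)$, definable from $\Gamma$, such that the sets definable from $\Gamma$ and a member of $V[p]$ are exactly the $\Delta(b)$ for $b\in V[p]$.

\begin{proposition}\label{prop:homog}
Every $p\in\PP$ decides every statement whose parameters are $\Gamma$ and members of $V[p]$. Hence, if $p\in\Gamma$ and $b\in V[p]$, then $\Delta(b)\cap V[p]\in V[p]$. In particular, every set of ordinals in $W$ lies in $V[p]$ for some $p\in\Gamma$.
\end{proposition}
\begin{proof}
Write the statement as $\psi(\Gamma,z^p)$, where $z\in V$ is a name. Let $\varphi(k,z,p,q)$ say that $q$ forces $\psi(\Gamma,z^p)$ if $k$ is even, and forces its negation if $k$ is odd. If $p$ does not decide the statement, then Theorem~\ref{thm:amalgam} gives a condition forcing both, which is absurd.

So $x\in V[p]$ belongs to $\Delta(b)$ exactly when $p$ forces this. By $(\dagger)$, that relation is definable in $V[p]$.
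\end{proof}

Let $\delta<\kappa$. We can cut any condition above $\delta$, and then adjoin a generic filter for $\Col(\omega,\delta)$ to its first coordinate. So by density $\delta$ is countable in $W$. By Propositions~\ref{prop:regular} and~\ref{prop:homog}, $\kappa$ is regular in $W$. Therefore $\kappa=\omega_1^W$.

\begin{proposition}
$\AC_\omega$ holds in $W$.
\end{proposition}
\begin{proof}
Suppose that $p_0$ forces that $\Delta(b)=\tup{S_k\mid k<\omega}$ is a sequence of non-empty sets in $W$, where $b\in V[p_0]$. Let $p\leq p_0$ and write $b=z^p$. For every $k$ there is $q\leq p$ such that, for some $c\in V[q]$, $q$ forces $\Delta(c)\in\Delta(z^p)(k)$.

Apply Theorem~\ref{thm:amalgam} to this property of $q$, obtaining $q^*$ and $\tup{q_k\mid k<\omega}\in V[q^*]$. By $(\dagger)$ we can choose suitable $c_k\in V[q_k]$ inside $V[q^*]$. Then $q^*$ forces that $k\mapsto\Delta(c_k)$ is a choice function in $W$. Such conditions $q^*$ are dense below $p_0$.
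\end{proof}

Theorem~\ref{thm:main} now follows from the next proposition.

\begin{proposition}
In $W$, every $f\colon[\kappa]^\kappa\to\power(\omega)$ has a homogeneous set of size $\kappa$.
\end{proposition}
\begin{proof}
Suppose that $p=(g,H)$, with $g\subseteq\QQ$ and $H\in\cG_m$, forces that $f_p=\Delta(z^p)$ is a counterexample in $W$. For $L\in\cG_{m+1}$, let $L^-$ be the set of points of $L$ of rank less than $m$, and let $L^+=L\setminus L^-$. Note that $L^-\in\cG_m$ by Theorem~\ref{thm:subsets}.

By $(\dagger)$ there is $A\in\cF$ which settles, for $\QQ\times\RR_m$, the statement ``$p$ forces that $f_p$ is a counterexample''. We may assume that $A$ also settles, for $\QQ\times\RR_{m+1}$ and every $k<\omega$, the statement
\[\psi_k(g,L):\qquad(g,L)\text{ forces that }k\in f_{(g,L^-)}(L^+).\]

Let $\eta\in H$ be an $A$-point of $H$, and take $L_0\in\cG_{m+1}(A^*)$ with $\min L_0>\eta$. Put
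\[L=(H\cap(\eta+1))\cup L_0,\qquad p'=(g,L^-),\qquad Z=L^+.\]
By Theorem~\ref{thm:subsets}, $\eta$ is an $A$-point of $L^-$. So $p'$ forces that $f=f_{p'}$ is a counterexample. We have $(g,L)\leq p'$, and we will reach a contradiction by showing that $(g,L)$ forces that $Z$ is homogeneous for $f$.

Assume that $(g,L)\in\Gamma$, and let $X\in W$ be an unbounded subset of $Z$. Put $L_X=L^-\cup X$. For each $\alpha\in L_X$, the set $Z\cap\alpha$ is bounded in $\alpha$, so $L_X$ and $L$ agree on some interval $(\xi,\alpha]$. It follows that every point of $L_X$ has the same rank as in $L$, and that $r_{L_X}(\kappa)=m+1$. It also follows that Theorem~\ref{thm:subsets}(1) applies to $L_X\cap L_0\subseteq L_0$. So $L_X$ is good and its labels above $\eta$ are in $A$.

By Proposition~\ref{prop:homog} there is $q=(h,K)\in\Gamma$ below $(g,L)$ with $X\in V[q]$. A final segment of $L_X$ is then a subset of $K$ which belongs to $V[q]$. By Theorem~\ref{thm:subsets}(2), $F^{L_X}_\kappa=\cF_{m+1}$. Hence $L_X\in\cG_{m+1}$ and $q\leq(g,L_X)$, so $(g,L_X)\in\Gamma$.

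The sets $L$ and $L_X$ agree up to and including their common $A$-point $\eta$. So $\psi_k(g,L)$ and $\psi_k(g,L_X)$ are equivalent for every $k$. We have $(L_X)^-=L^-$ and $(L_X)^+=X$. By Proposition~\ref{prop:homog}, $(g,L)$ decides whether $k\in f(Z)$, and $(g,L_X)$ decides whether $k\in f(X)$. Both conditions are in $\Gamma$, so $f(X)=f(Z)$.
\end{proof}

\subsection{The only measurable cardinal}
\begin{theorem}\label{thm:only}
If a $(\kappa+2)$-strong cardinal $\kappa$ is consistent with $\ZFC$, then it is consistent with $\ZF+\AC_\omega$ that $\omega_1$ is a strong partition cardinal and the only measurable cardinal.
\end{theorem}
\begin{proof}
By passing to a rank initial segment, we may assume that $V$ has no measurable cardinal above $\kappa$. In $W$, $\omega_1$ is measurable by Theorem~\ref{thm:kleinberg}. Suppose that $U\in W$ is a measure on some $\theta>\kappa$. By Proposition~\ref{prop:homog}, $U\cap V[p]\in V[p]$ for some $p\in\Gamma$. So $\theta$ is measurable in $V[p]$, and in particular it is inaccessible in $V$. Then $V[p]$ is an extension of $V$ by a forcing of size less than $\theta$. By the L\'evy--Solovay theorem, $\theta$ is measurable in $V$, which is a contradiction.
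\end{proof}

So $\DC$ cannot be weakened to $\AC_\omega$ in Theorem~\ref{thm:kleinberg}. The failure of $\DC$ can also be seen directly, without any assumption on the cardinals above $\kappa$.

\begin{proposition}
$\DC$ fails in $W$.
\end{proposition}
\begin{proof}
Let $p=(g,X)$ with $X\in\cG_m$. Let $A$ settle the statement ``there is $(g,L)\leq p$ such that every sufficiently large point of $X$ is a limit point of $L$'', and let $\eta\in X$ be an $A$-point. For $L_0\in\cG_{2\cdot m+1}(A^*)$ above $\eta$, the statement is true of $(g,(X\cap(\eta+1))\cup\pi_1(L_0))$. So it is true of $p$.

Consider the set of functions $\alpha\mapsto\min(H\setminus(\alpha+1))$ for $(g,H)\in\Gamma$. It belongs to $W$, and by density it has no minimal element under eventual strict domination. As $\kappa$ is regular, it contains no infinite descending sequence in $W$.
\end{proof}

\subsection{The exact strength?}\label{sec:lower}
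The following lower bound uses only standard core model methods and may be known to experts. We include it to locate the strength of the relation.

\begin{theorem}\label{thm:lower}
Assume $\ZF$ and $\omega_1\to(\omega_1)^{\omega\cdot\omega}_2$. Then there is an inner model with a cardinal $\alpha$ such that $o(\alpha)=\alpha^{++}$.
\end{theorem}
\begin{proof}
Suppose not, and let $K$ be Mitchell's core model as computed in $\HOD$. We use three of its properties in a model of $\ZFC$ with no such inner model \cite{Mitchell84,MitchellHB}. It is unchanged by set forcing. It contains every normal $K$-ultrafilter whose ultrapower is well-founded. Finally, every elementary embedding of $K$ into a transitive class is an iterated ultrapower.

Let $\kappa=\omega_1$. The first assertion of Theorem~\ref{thm:kleinberg} only requires the exponent $\omega+\omega$ \cite{Kleinberg70}, so the club filter $U$ is a normal measure on $\kappa$. In particular $\kappa$ is regular, and $\power(\alpha)\cap K$ is countable for all $\alpha<\kappa$.

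For $s\in[\kappa]^{\omega\cdot\omega}$, let $s'$ be the set of suprema of its $\omega$-blocks. Give $s$ the colour $0$ if no member of $K$ splits $s'$ into two infinite parts. By diagonalising against $\power(\sup s)\cap K$ and discarding blocks, we can thin any $s$ to a set of colour $0$. So there is a homogeneous set of colour $0$, and we let $C$ be the club of its limit points below $\kappa$. Every subset of $C$ of order type $\omega$ has the form $s'$ for some subset $s$ of the homogeneous set. Hence no member of $K$ splits $C$ into two unbounded parts. Therefore
\[D=U\cap K=\{A\in\power(\kappa)\cap K\mid C\setminus A\text{ is bounded in }\kappa\}.\]

By Vop\v{e}nka's theorem, $N=\HOD_{\{C\}}$ is a generic extension of $\HOD$, so $K^N=K$. Let $i\colon N\to N'$ be the ultrapower by $U\cap N\in N$. Then $C\in N'$, and $K^{N'}=i(K)$ has the same subsets of $\kappa$ as $K$. So $D\in N'$, where it is a countably complete normal $i(K)$-ultrafilter. It follows that $D\in i(K)$. But $i\restriction K$ is an iterated ultrapower whose derived normal measure is $D$, so $D\notin i(K)$. This is a contradiction.
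\end{proof}

\begin{question}
What is the exact consistency strength of $\omega_1\to(\omega_1)^{\omega_1}_2$ over $\ZF$? Does adding $\AC_\omega$ increase it?
\end{question}
\begin{question}
Can the least inaccessible cardinal be a strong partition cardinal?
\end{question}

\end{document}
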